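# Blow-up rate and continuity of the velocity at single-bubble singularities in magnetoviscoelasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-time singularities of a two-dimensional model for magnetoviscoelastic materials, which couples the Navier–Stokes equations, a regularized equation for the deformation gradient and the Landau–Lifshitz–Gilbert equation. We consider any strong solution in which one bubble of degree $\pm1$ collapses at an interior point at time $T$. No symmetry and no smallness of the coupling are assumed. First, we prove a dichotomy. Either the size of the bubble is asymptotic to $c\,(T-t)/|\log(T-t)|^2$ and its orientation converges, or its size is $O((T-t)^s)$ for every $s<3/2$. Second, we prove that the velocity stays bounded and continuous. This disproves a conjecture of Lai, Lin, Wang, Wei and Zhou for the nematic liquid crystal flow. Finally, we show that the first rate occurs for all values of the coefficients.

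## 1 Introduction

In a magnetoviscoelastic material the magnetization is carried by the flow and acts back on it through a stress. In two dimensions its exchange energy can concentrate at a point in finite time. This article determines how fast this happens and whether the velocity blows up as well.

Let $\Omega\subset\mathbb R^2$ be a bounded $C^\infty$-domain. The velocity $v$, the deformation gradient $F$ and the magnetization $M\in\mathbb S^2$ satisfy

$$\partial_tv+(v\cdot\nabla)v+\nabla p-\nu\Delta v=\operatorname{div}\big(W'(F)F^\top-\nabla M\odot\nabla M\big)+\nabla^\top H_{\rm ext}M,\qquad \operatorname{div}v=0,\tag{1.1}$$

$$\partial_tF+(v\cdot\nabla)F-\nabla vF=\kappa\Delta F,\tag{1.2}$$

$$\partial_tM+(v\cdot\nabla)M=-\alpha M\times(M\times H_{\rm eff})-\beta M\times H_{\rm eff}.\tag{1.3}$$

Here $H_{\rm eff}=\Delta M-\kappa_a(M\cdot e_3)e_3+H_{\rm ext}$, and the coefficients satisfy $\nu,\kappa,\alpha>0$, $\kappa_a\ge0$ and $\beta\in\mathbb R$.

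The model is described in [2]. For $\nu=\alpha=\beta=\kappa_a=1$, Kalousek, Kortum and Schlömerkemper [10] obtained global weak solutions of small energy, local strong solutions and weak-strong uniqueness. De Anna, Kortum and Schlömerkemper [8] removed the smallness on the torus by admitting singular times. They raised the possibility that a singularity of $M$ causes a blow-up of $v$.

Singularities are better understood for several subsystems. For the harmonic map heat flow they were found by Chang, Ding and Ye [6]. Van den Berg, Hulshof and King [3] predicted the bubble sizes
$$(T-t)^k|\log(T-t)|^{-2k/(2k-1)},\qquad k=1,2,\dots$$
Within the equivariant class, the bound $o(T-t)$ was proved in [1], and Raphaël and Schweyer [12] constructed solutions with all these rates. Without symmetry, solutions with $k=1$ were constructed by gluing in three settings:

- the harmonic map heat flow, by Dávila, del Pino and Wei [7];
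- the Landau–Lifshitz–Gilbert equation, by Wei, Zhang and Zhou [17];
- the nematic liquid crystal flow with small coupling, by Lai, Lin, Wang, Wei and Zhou [11].

The authors of [11] conjectured, in the remark following their main theorem, that $\|v(t)\|_\infty\sim|\log(T-t)|$ for their solutions.

These constructions concern particular solutions. For general solutions of the harmonic map heat flow there are results on the regularity of the limit map and upper bounds on the bubble size, see [14] and, more recently, [9, 13]. We know of no result that identifies the rate of a general solution outside a symmetry class, even for that flow.

We prove such a result in Theorem 2.3 for every interior singularity with a single bubble of degree $\pm1$. Theorem 2.4 shows that $v$ is continuous at such a singularity, so the conjecture of [11] is false. Theorem 2.5 shows that the rate $k=1$ occurs for all coefficients. We do not treat boundary singularities or several bubbles at one point, and we do not classify the rates $k\ge2$.

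Our main unknown is the antiholomorphic derivative $\Psi$ of $M$, whose use for the harmonic map heat flow goes back to Topping [16] and Song and Waldron [14]. Precession and the fluid rule out the maximum principle. We use instead that $\Psi$, viewed as a vector in $\mathbb C^3$, solves a heat equation with constant coefficients and a source concentrated on the bubble. Together with the Stokes system, this source is dissipative. Computing its total flux gives a recursion for the averages of $\Psi$ over dyadic scales. This recursion plays the role of the nonlocal modulation equation of [3, 7], but it holds for arbitrary solutions.

Section 2 contains the notation and the main theorems. Section 3 proves the results on the rate and on the velocity, and Section 4 proves the existence result. Auxiliary inequalities are collected in the Appendix.

## 2 Statement of the main results

We impose
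$$v=0,\quad F=0,\quad(\nabla M)n=0\ \text{ on }\partial\Omega,\qquad (v,F,M)(0)=(v_0,F_0,M_0).\tag{2.1}$$
Data in $H^1\times H^1\times H^2$ are called *admissible* if they satisfy these boundary conditions, $\operatorname{div}v_0=0$ and $|M_0|=1$. The elastic energy density $W\in C^2$ is convex, with $W(0)=0$, $W'(0)=0$, $W(A)\ge C^{-1}|A|^2-C$ and $|W''|\le C$. We assume $H_{\rm ext}\in C^1([0,\infty)\times\overline\Omega)$.

We write $A\odot B=A^\top B$ and identify $x\in\mathbb R^2$ with $z=x_1+ix_2$. Dot and cross products are extended bilinearly to $\mathbb C^3$. In $L^rL^s$ the first exponent refers to time. We set $Q_\rho(t_0,x_0)=(t_0-\rho^2,t_0)\times B_\rho(x_0)$ and omit the centre when it is the origin.

Let
$$\mathcal P(w)=\frac{(2\operatorname{Re}w,\ 2\operatorname{Im}w,\ 1-|w|^2)}{1+|w|^2},\qquad U(z)=\mathcal P(1/z).$$
For $g=(\xi,\lambda,R)\in\mathbb R^2\times(0,\infty)\times O(3)$, the *bubble* with centre $\xi$, size $\lambda$ and orientation $R$ is $U_g(x)=R\,U((x-\xi)/\lambda)$. The bubbles are exactly the finite-energy harmonic maps $\mathbb R^2\to\mathbb S^2$ of degree $\pm1$.

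**Definition 2.1.** A solution of (1.1)–(1.3), (2.1) is *strong* on $[0,T)$ if, on every compact subinterval, $(v,F,\nabla M)\in L^\infty H^1\cap L^2H^2$ and $\partial_t(v,F,M,\nabla M)\in L^2L^2$.

Admissible data generate a unique maximal strong solution [10, Theorems 2.4 and 2.5]; the values of the coefficients play no role there. It satisfies
$$\begin{aligned}\frac{d}{dt}\int_\Omega&\Big(\tfrac12|v|^2+W(F)+\tfrac12|\nabla M|^2+\tfrac{\kappa_a}2M_3^2-H_{\rm ext}\cdot M\Big)\\&+\int_\Omega\Big(\nu|\nabla v|^2+\kappa W''(F)\nabla F\cdot\nabla F+\alpha|M\times H_{\rm eff}|^2\Big)=-\int_\Omega\partial_tH_{\rm ext}\cdot M.\end{aligned}\tag{2.2}$$
Testing (1.2) with $|F|^{s-2}F$ and applying Ladyzhenskaya's inequality to $|F|^{s/2}$ gives $\frac d{dt}\|F\|_s^s\le C_s\|\nabla v\|_2^2\|F\|_s^s$. Hence, up to any finite existence time,
$$v,F\in L^\infty L^2\cap L^2H^1,\qquad \Delta M+|\nabla M|^2M\in L^2L^2,\qquad F\in L^\infty L^s\quad(2\le s<\infty).\tag{2.3}$$

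**Definition 2.2.** A strong solution on $[0,T)$, $T<\infty$, has a *simple singularity* at $(T,x_*)$, $x_*\in\Omega$, if there are parameters $g(t)=(\xi(t),\lambda(t),R(t))$ with $\xi(t)\to x_*$ and $\lambda(t)\to0$ as $t\uparrow T$, such that
$$\lim_{r\to0}\ \limsup_{t\uparrow T}\ \|\nabla(M(t)-U_{g(t)})\|_{L^2(B_r(x_*))}=0.$$

**Theorem 2.3 (Blow-up rate).** *At every simple singularity exactly one of the following holds.*

*(i) There are $c_*>0$ and $R_*\in O(3)$ such that, as $t\uparrow T$,*
$$\lambda(t)=\big(c_*+o(1)\big)\frac{T-t}{|\log(T-t)|^2},\qquad R(t)\to R_*.$$

*(ii) $\lambda(t)=O((T-t)^s)$ for every $s<3/2$.*

**Theorem 2.4 (Continuity of the velocity).** *Let $(T,x_*)$ be a simple singularity. For some $r>0$, the velocity extends continuously to the closure of $Q_r(T,x_*)$, and there*
$$|v(t,x)-v(t,x')|\le C\,\big|\log|x-x'|\big|^{-1/2}.$$
*Moreover, $\xi(t)=x_*-(T-t)\,v(T,x_*)+o(T-t)$.*

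**Theorem 2.5 (Occurrence and persistence of the first rate).** *Let $H_{\rm ext}=0$. For every $\Omega$, every $W$ and all coefficients as above, there is a continuous curve $[-1,1]\to C^2(\overline\Omega)$ of smooth admissible data with the following property. Every continuous curve of smooth admissible data that is sufficiently close to it, uniformly in $C^2(\overline\Omega)$, contains a datum whose solution develops a simple singularity of type (i).*

The proofs of Theorem 2.3, of the bound on $v$ and of its spatial modulus of continuity use only the equations and (2.3) near $(T,x_*)$. They are therefore independent of the boundary conditions. They also apply when $v\equiv0$ and (1.1), (1.2) are omitted, which covers the Landau–Lifshitz–Gilbert equation and the harmonic map heat flow.

After a rescaling of time and velocity, the system of [11] is the case $F=0$, $H_{\rm ext}=0$, $\beta=\kappa_a=0$. By the main theorem of [11], the singularities constructed there are simple, and the velocity is bounded away from them. Thus $\|v(t)\|_\infty$ remains bounded for those solutions.

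## 3 Proof of Theorems 2.3 and 2.4

Both theorems follow from the same local estimates. Fix $\delta\in(0,\frac1{10}]$ and put
$$\theta=1-\delta,\qquad\gamma=1-2\delta,\qquad\sigma=\alpha-i\beta.$$
Constants in $\lesssim$ and $O(\cdot)$ depend only on $\nu,\alpha,\beta,\delta$, unless stated otherwise. Let $\chi$ be a smooth radial cutoff with $\chi=1$ on $B_{1/4}$ and support in $B_{1/2}$, and put $\chi_r=\chi(\cdot/r)$.

### 3.1 The local problem

For a map $u$ into $\mathbb S^2$ set
$$\tau=\Delta u+|\nabla u|^2u,\qquad S=\nabla u\odot\nabla u-\tfrac12|\nabla u|^2I,\qquad\mathbf q=\partial_1u\times\partial_2u,\qquad q=u\cdot\mathbf q.$$
We consider solutions in $Q_{1000}$, strong up to every negative time, of
$$\begin{aligned}&\partial_tv-\nu\Delta v+\nabla p=\operatorname{div}\Sigma,\qquad\operatorname{div}v=0,\qquad\Sigma=\Sigma_0-v\otimes v-S,\\&m:=\partial_tu+(v\cdot\nabla)u=\alpha\tau-\beta u\times\tau+f.\end{aligned}\tag{3.1}$$
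The large radius only leaves room for enlarging balls. For a sufficiently small $\varepsilon>0$, we assume that at each time there is a parameter $g$ with $R\in SO(3)$ and
$$\|\nabla(u-U_g)\|_{L^2(B_{1000})}+\lambda\le\varepsilon,\qquad|\xi|\le1.\tag{3.2}$$
We also assume
$$\|v\|_{L^\infty L^2}+\|\nabla v\|_{L^2L^2}+\|\tau\|_{L^2L^2}+\|\Sigma_0\|_{L^\infty L^{2/\delta}}+\|f\|_{L^\infty L^\infty}\le\varepsilon.\tag{3.3}$$

Let $D=\partial_1-i\partial_2$, $\bar D=\partial_1+i\partial_2$ and $y^\sharp=y-i\,u\times y$. Define
$$\Psi=(\bar Du)^\sharp,\qquad\Gamma=(Du)^\sharp,\qquad N=|\nabla\Psi|+|\nabla v|+|f|.$$
The field $\Psi$ vanishes for bubbles with $R\in SO(3)$. Since $\Psi\cdot u=0$ and $\mathbf q=qu$, direct computation gives
$$\tfrac12|\nabla u|^2=q+\tfrac14|\Psi|^2,\qquad D\Psi=\tau^\sharp-\tfrac12|\Psi|^2u,\qquad\bar Du\cdot\bar Du=\Psi\cdot\bar Du=-u\cdot\bar D\Psi.\tag{3.4}$$
Up to constant factors, the entries of $S$ are the real and imaginary parts of $\bar Du\cdot\bar Du$. Therefore
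$$|S|\lesssim\min\{|\Psi||\nabla u|,\ |\nabla\Psi|\},\qquad|\tau|\lesssim|\nabla\Psi|,\qquad|m|\lesssim N.\tag{3.5}$$

For tangent vectors $y$ we have $(u\times y)^\sharp=iy^\sharp$. Hence $m^\sharp=\sigma D\Psi+G$, where $G=\frac\sigma2|\Psi|^2u+f^\sharp$. Differentiating $\Psi$ and $\Gamma$ along the flow, we obtain
$$(\partial_t+v\cdot\nabla)\Psi=\sigma\Delta\Psi+\bar DG+J,\qquad J=-\sum_j(\bar Dv_j)(\partial_ju)^\sharp-2i\,m\times\bar Du,\tag{3.6}$$
$$(\partial_t+v\cdot\nabla)\Gamma=\sigma D^2\Psi+DG+J',\tag{3.7}$$
where $J'$ is defined like $J$, with $D$ in place of $\bar D$. We have
$$|J|+|J'|\lesssim N|\nabla u|,\qquad\operatorname{Re}(J\cdot\overline\Psi)=-2\,S:\nabla v.\tag{3.8}$$
For the last identity, use that $m\times\bar Du$ is parallel to $u$, that $\operatorname{div}v=0$, and that
$$(\partial_ju)^\sharp\cdot\overline{(\partial_ku)^\sharp}=2\,\partial_ju\cdot\partial_ku-2i\,u\cdot(\partial_ju\times\partial_ku).$$

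**Lemma 3.1.** *The parameters can be chosen locally absolutely continuous in time, with (3.2) valid for $C\varepsilon$ and with $|\xi|\le2$, so that the following holds. For $4\lambda\le r\le100$,*
$$\|\nabla(u-U_g)\|_{L^2(B_r(\xi))}\lesssim\inf_{g'}\|\nabla(u-U_{g'})\|_{L^2(B_r(\xi))}.$$
*If $\bar v$ is the mean of $v$ over $B_\lambda(\xi)$, then*
$$|\dot\xi-\bar v|+|\dot\lambda|\lesssim\|N\|_{L^2(B_\lambda(\xi))},\tag{3.9}$$
$$\lambda^{-1}\|\Psi\|_{L^2(B_\lambda(\xi))}\lesssim\|\nabla\Psi\|_{L^2(B_\lambda(\xi))}.\tag{3.10}$$
*Furthermore, $\|\Psi\|_{L^\infty L^2}+\|\nabla\Psi\|_{L^2(Q_{900})}\lesssim\varepsilon$.*

*Proof.* Normalize a nearby bubble to $U$, and let $c$ be the mean of $u-U$ over $B_2$. Since $|u|=|U|=1$, the function $2c\cdot U+|c|^2$ is bounded in $L^2(B_2)$ by $C\|\nabla(u-U)\|_{L^2(B_2)}$. The functions $1,U_1,U_2,U_3$ are linearly independent, so the same bound holds for $\|u-U\|_{L^2(B_2)}$. We also note that a bubble whose gradient is close to $\nabla U$ in $L^2(B_2)$ has parameters close to $(0,1,I)$, because gradients converge weakly to zero when the parameters degenerate.

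Let $\Xi_1,\dots,\Xi_6$ be the derivatives of $U_g$ with respect to $g$ at $(0,1,I)$. They are analytic and linearly independent. We impose
$$\int\chi(y)\big(R^{-1}u(\xi+\lambda y)-U(y)\big)\cdot\Xi_k(y)\,dy=0,\qquad k=1,\dots,6.$$
At $u=U$ the derivative of these conditions in $g$ is the negative of a Gram matrix. The implicit function theorem gives a locally unique $g$, depending smoothly on $u\in L^2(B_2)$. This proves the first assertion.

Now differentiate the conditions in time, using $\partial_tu+\bar v\cdot\nabla u=m-(v-\bar v)\cdot\nabla u$. This bounds the left side of (3.9) by $C\lambda^{-1}\int_{B_\lambda(\xi)}(|m|+|v-\bar v||\nabla u|)$, and Poincaré's inequality gives (3.9).

Let $c'$ be the mean of $\Psi$ over $B_\lambda(\xi)$. The mean of $u\otimes u$ over this ball is uniformly positive definite, and $c'\cdot u=(c'-\Psi)\cdot u$. Thus (3.10) also follows from Poincaré's inequality.

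Next, $|\Psi|\lesssim|\nabla(u-U_g)|+|u-U_g||\nabla U_g|$. The quadratic mean of $u-U_g$ over $B_{2^j\lambda}(\xi)$ is $O((1+j)\varepsilon)$, so $\|\Psi\|_2\lesssim\varepsilon$. Finally, let $\zeta$ be a cutoff. By (3.4) and $\|\nabla(\zeta\Psi)\|_2=\|D(\zeta\Psi)\|_2$, the bound on $\nabla\Psi$ follows once we absorb
$$\|\zeta|\Psi|^2\|_2\lesssim\|\nabla(\zeta|\Psi|^2)\|_1\lesssim\varepsilon\big(\|\nabla(\zeta\Psi)\|_2+\|\Psi\nabla\zeta\|_2\big).\qquad\square$$

The energy does not control $\bar v$ uniformly in $\lambda$. We obtain this control from the following estimate in the Lorentz space $L^{2,1}$, which is recalled in the Appendix.

**Lemma 3.2.** *If $B_\lambda(\xi)\subset B_r(x)\subset B_{20}$, then*
$$\|S\|_{L^{2,1}(B_r(x))}\lesssim H:=\|\nabla\Psi\|_{L^2(B_{20r}(x))}+r^{-1}\|\Psi\|_{L^2(B_{20r}(x))}.$$

*Proof.* Cover the ball by $B_\lambda(\xi)$ and dyadic annuli about $\xi$ of radii $r_j=2^j\lambda$. Let $u_j$ and $s_j$ be the $L^2$-norms of $\nabla u$ and $\Psi$ on slight enlargements of these sets. On each set apply (A.1) to $\Psi\cdot\bar Du$, and estimate $\nabla^2u$ by (A.2). The latter applies on balls whose radius is a small fixed multiple of $r_j$, by (3.2). After summation and the Cauchy–Schwarz inequality,
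$$\|S\|_{L^{2,1}(B_r(x))}\lesssim H+\sum_ju_js_j/r_j.$$
Lemma A.1 gives
$$u_j\lesssim2^{-\theta j}+(r_j/r)^\theta+\sum_k2^{-\theta|j-k|}s_k.$$
Comparing successive means of $\Psi$, starting either from (3.10) or from the outer ball, we get
$$s_j/r_j\lesssim H\min\{1+j,\ 1+|\log(r/r_j)|\}.$$
So the first two terms in the bound on $u_j$ contribute $O(H)$. Since $\theta>\frac12$, the third contributes at most $C\sum_js_j^2/r_j\lesssim\int|\Psi|^2/|y-\xi|\,dy$. This is $O(H)$ by Hardy's inequality in $W^{1,1}$. $\square$

Let $\mathcal O$ be the Stokes kernel of Lemma A.2. By (3.5) and Lemma 3.1, $\|\Sigma\|_{L^2(Q_{20})}\lesssim\varepsilon$. We have
$$v=v^0+\mathcal O*(1_{Q_{20}}\Sigma),\qquad|v^0|+|\nabla v^0|\lesssim\varepsilon\ \text{ in }Q_{10}.\tag{3.11}$$
Indeed, $v^0$ is divergence-free and $O(\varepsilon)$ in $L^\infty L^2\cap L^2H^1$, and its curl solves the heat equation in $Q_{20}$.

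Lemma 3.2 and (A.1) give $\|\Sigma\|_{L^2L^{2,1}(Q_{20})}\lesssim\varepsilon$. Hence $\|v\|_{L^2L^\infty(Q_{10})}\lesssim\varepsilon$ by Lemma A.2. Now (3.9) yields
$$|\xi(t)-\xi(t')|+|\lambda(t)-\lambda(t')|\lesssim\varepsilon|t-t'|^{1/2},\qquad t,t'\in(-100,0).\tag{3.12}$$
In particular $\xi$ and $\lambda$ extend to $t=0$, where $\lambda$ may vanish.

**Lemma 3.3.** *Let $(T,x_*)$ be a simple singularity and $\varepsilon>0$. After changing the signs of $M$, $H_{\rm ext}$ and $\beta$ if necessary, the pair $(rv,M)(T+r^2t,x_*+rx)$ satisfies (3.1)–(3.3) for all small $r$.*

*Proof.* The lower-order terms in (1.3) form a bounded tangent field $f$. The bounded force $\nabla^\top H_{\rm ext}M$ is locally the divergence of a bounded tensor. Adding $W'(F)F^\top$ to this tensor gives $\Sigma_0$. By (2.3), the last four terms of (3.3) tend to zero under rescaling.

Fix a cylinder with top point $(T,x_*)$ on which $\nabla(M-U_g)$ is small. Since $M$ is continuous in $H^1$, $\det R$ is constant near $T$, and the change of signs makes it $+1$. Of all the smallness assumptions, the proofs of Lemmas 3.1 and 3.2 and of (3.11) need only that of $\nabla(u-U_g)$. On the fixed cylinder they therefore give, near $(T,x_*)$, that $\Sigma\in L^2L^2$, $v\in L^2L^\infty$ and $\dot\xi,\dot\lambda\in L^2$.

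It follows that $|\xi(t)-x_*|+\lambda(t)=o(\sqrt{T-t})$, which gives (3.2). By (3.11), $v$ is locally the sum of a bounded field and a field that is continuous in $L^2$ up to time $T$. So the first term of (3.3) tends to zero as well. $\square$

If $g'$ denotes the parameters of Definition 2.2 and $g$ those of Lemma 3.1, then $\lambda'/\lambda\to1$, $R'-R\to0$ and $\xi'-\xi=o(\lambda)$. It suffices to prove the theorems for $g$.

### 3.2 Morrey estimates

Fix $(t_0,x_0)\in\overline{Q_4}$. Let $\rho_n=2^{-n}$ for $n\ge0$, and write $Q^n=Q_{\rho_n}(t_0,x_0)=I^n\times B^n$. Put
$$[\Phi]_n=\sup_{I^n}\|\Phi\|_{L^2(B^n)}+\|\nabla\Phi\|_{L^2(Q^n)}.$$
We measure the size and oscillation of $\Psi$ and the size of $v$ by
$$A_n=\rho_n^{-1}[\Psi]_n,\qquad X_n=\rho_n^{-1}\min_{c\in\mathbb C^3}[\Psi-c]_n,\qquad V_n=\rho_n^{-1}\|v\|_{L^4(Q^n)}.$$
The lower-order terms and the influence of larger scales are measured by
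$$Y_n=\rho_n^{-1}\big\||\Psi|^2+|v|^2+|\Sigma_0|+|f|\big\|_{L^2(Q^n)},\qquad Z_n=\varepsilon\rho_n+\sum_{j\le n}2^{j-n}(X_j+Y_j).$$
Finally, let
$$\omega_n=\inf_{0<\mu<1/4}\Big(|\log\mu|^{-1/2}+\sup_{I^n}\|\nabla u\|_{L^2(B^n\setminus B_{\mu\rho_n}(x_0))}\Big).$$

By (3.5), $\|\Sigma\|_{L^2(Q^j)}\lesssim\rho_j(X_j+Y_j)$. In (3.11), split $\Sigma$ into its part on $Q_{2\rho_n}(t_0,x_0)$ and its parts on the surrounding dyadic shells, and apply Lemma A.2. For $A_n$, compare the minimizing constants in successive $X_j$. This gives
$$\rho_n^{-1}\|N\|_{L^2(Q^n)}\lesssim Z_n,\qquad A_n+V_n\lesssim\varepsilon+\sum_{j<n}(X_j+Y_j).\tag{3.13}$$

**Lemma 3.4.** *For every $n$,*
$$Z_n\lesssim\varepsilon\rho_n^\gamma+\max_{j\le n}2^{-\gamma(n-j)}(\omega_jA_j+Y_j).\tag{3.14}$$

*Proof.* We first show that, for $k\ge2$,
$$X_{n+k}\lesssim2^{-k}Z_n+2^{3k}(\omega_nA_n+Y_n).\tag{3.15}$$
Rescale $Q^n$ to $Q_1$ and drop the index $n$. Fix $\mu\in(0,\frac14)$ and write $\omega$ for the corresponding bracket in the definition of $\omega_n$. Let $c$ be the minimizing constant in $X$. Let $\zeta$ be a smooth cutoff that equals $1$ on $Q_{1/2}$ and vanishes near the parabolic boundary of $Q_1$.

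Solve on $(-1,0)\times\mathbb R^2$
$$(\partial_t-\sigma\Delta)h=(\partial_t\zeta-\sigma\Delta\zeta)(\Psi-c)-2\sigma\nabla\zeta\cdot\nabla\Psi,\qquad h(-1)=0.$$
Then $h$ is $O(X)$ in $L^2H^2\cap H^1L^2\cap L^\infty H^1$, and $|\nabla h|+|\partial_th|\lesssim X$ on $Q_{1/4}$. The function $w=\zeta(\Psi-c)-h$ satisfies
$$(\partial_t-\sigma\Delta)w=\zeta\big(\bar DG-\operatorname{div}(\Psi\otimes v)+J\big).$$
Write $\zeta w=\zeta^2\Psi-\phi$, where $\phi=\zeta(\zeta c+h)$ is $O(A)$ in the same norms as $h$. Let $\|w\|$ be the norm in $L^\infty L^2\cap L^2H^1$, and let $\iint$ denote integration over $(-1,t)\times\mathbb R^2$. Testing with $\overline w$ and using (3.8), we get
$$\tfrac12\|w(t)\|_2^2+\alpha\iint|\nabla w|^2\le CY\|w\|-2\iint\zeta^2S:\nabla v+\Big|\iint J\cdot\overline\phi\Big|.$$

Consider the second term on the right. With $\mathcal T\Sigma=\nabla(\mathcal O*\Sigma)$, formula (3.11) gives
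$$\zeta\nabla v=-\mathcal T(\zeta S)+\mathcal T(\zeta(\Sigma+S))+\mathcal C.$$
Here $\mathcal C$ consists of $\zeta\nabla v^0$ and the commutator of $\zeta$ and $\mathcal T$ applied to the truncated stress. The kernel of this commutator is $O(\min\{1,\mathsf d\}\,\mathsf d^{-4})$, where $\mathsf d$ is the parabolic distance. The parabolic Hardy–Littlewood–Sobolev inequality for the near part, and summation over the outer shells, give $\|\mathcal C\|_{L^4(Q_1)}\lesssim Z$.

The two bounds for $S$ in (3.5), used outside and inside $B_\mu$ respectively, give $\|S\|_{L^{4/3}(Q_1)}\lesssim\omega A$. By Lemma A.2, $\iint\zeta S:\mathcal T(\zeta S)\le0$. We conclude that
$$-\iint\zeta^2S:\nabla v\le C(XY+\omega AZ).$$

For the last term, let $\eta$ be the logarithmic cutoff that equals $1$ on $B_\mu$ and $0$ outside $B_{\sqrt\mu}$. Then $\|\nabla\eta\|_2\lesssim|\log\mu|^{-1/2}$. By (3.8) and (3.13),
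$$\Big|\iint(1-\eta)J\cdot\overline\phi\Big|\lesssim\omega Z\|\phi\|_{L^2L^\infty}\lesssim\omega AZ.$$
On the remaining part we express $J$ through (3.6) and integrate by parts:
$$\Big|\iint\eta J\cdot\overline\phi\Big|\lesssim X\|\eta\phi(t)\|_2+\|\eta(\Psi-c)\|_{L^2L^2}\|\partial_t\phi\|_{L^2L^2}+(X+Y)\|\nabla(\eta\phi)\|_{L^2L^2}\lesssim\omega AZ.$$
Here we used $\|\cdot\|_{L^2(B_{\sqrt\mu})}\lesssim\mu^{1/4}\|\cdot\|_{H^1(B_1)}$.

Altogether $\|w\|^2\lesssim Z(\omega A+Y)$. On $Q_{1/4}$ we have $\Psi=c+h+w$, so $X_{n+k}\lesssim2^{-k}X+2^k\|w\|$. Young's inequality and the infimum over $\mu$ give (3.15).

Now put $\mathcal X=\max_{j\le n}2^{\gamma j}X_j$ and $\mathcal Y=\varepsilon+\max_{j\le n}2^{\gamma j}(\omega_jA_j+Y_j)$. For $j\le n$ we have $2^{\gamma j}Z_j\lesssim\mathcal X+\mathcal Y$. Hence (3.15) implies $\mathcal X\le C2^{-(1-\gamma)k}\mathcal X+C_k\mathcal Y$. A large fixed $k$ gives (3.14). $\square$

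**Proposition 3.5.** *For every centre in $\overline{Q_4}$,*
$$A_n+V_n+Z_n\lesssim\varepsilon\rho_n^{-\delta},\qquad Y_n\lesssim\varepsilon\rho_n^\gamma.\tag{3.16}$$
*At every time in $(-16,0)$ and for $\lambda\le r\le10$,*
$$\|\nabla u\|_{L^2(B_{2r}(\xi)\setminus B_r(\xi))}+\|\nabla(u-U_g)\|_{L^2(B_{2r}(\xi))}\lesssim(\lambda/r)^\theta+\varepsilon r^\theta.\tag{3.17}$$
*At the same times, for $x\in B_4$, $d=|x-\xi|+\lambda$ and $r\le d/2$,*
$$\|\nabla u\|_{L^2(B_r(x))}\lesssim(r\lambda/d^2)^\theta+\varepsilon r^\theta.\tag{3.18}$$
*If $x_0=\xi(t_0)$ and $\rho_n\ge2\lambda(t_0)$, then*
$$\|v\|_{L^2L^\infty(Q^n)}\lesssim\varepsilon\rho_n^\theta,\qquad\int_{I^n}\big(|\dot\xi|+|\dot\lambda|\big)\lesssim\varepsilon\rho_n^{1+\theta}.\tag{3.19}$$

*Proof.* Ladyzhenskaya's inequality gives $Y_j\lesssim\varepsilon(A_j+V_j)+\varepsilon\rho_j^\theta$. Inserting (3.14) into (3.13), we find
$$A_n+V_n\lesssim\varepsilon+\sum_{j<n}(\omega_j+\varepsilon)(A_j+V_j).$$
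Let $d_0=|x_0-\xi(t_0)|+\lambda(t_0)$. Fix a small $\mu$ and let $\varepsilon\le\mu^2$. By (3.2), (3.12) and the explicit form of $U_g$, we have $\omega_j\lesssim|\log\mu|^{-1/2}$ unless $\mu^2\le d_0/\rho_j\le\mu^{-1}$. There are $O(|\log\mu|)$ exceptional indices, and $\omega_j\lesssim1$ for all $j$. If $\mu$ is small enough, the discrete Gronwall lemma gives $A_n+V_n\lesssim\varepsilon2^{\delta n}$. The rest of (3.16) follows from the definitions.

In particular $\|\Psi(t)\|_{L^2(B_r(x))}\lesssim\varepsilon r^\theta$. Apply Lemma A.1 about $\xi$, with a large multiple of $\lambda$ as inner radius. This gives the first bound in (3.17). Applying it about $x$, with inner radius zero and a small multiple of $d$ as outer radius, then gives (3.18).

For the second bound in (3.17), we may assume that the right side is small. Extend $u$ across a suitable circle of radius between $2r$ and $4r$ by (A.3). The extension has degree one by (3.2). By (3.4), its energy exceeds $4\pi$ by at most a constant times the square of the right side of (3.17). Now apply (A.4) and Lemma 3.1.

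For (3.19), split $\Sigma$ as in the proof of (3.13). By (3.12), Lemma 3.2, (A.1) and (3.16), the near part is $O(\varepsilon\rho_n^\theta)$ in $L^2L^{2,1}$. The far part contributes $O(\varepsilon\rho_n^{-\delta})$ to $|v|$. Lemma A.2 and (3.9) finish the proof. $\square$

### 3.3 The flux through the bubble

We now remove the loss $\rho_n^{-\delta}$ in (3.16). Let $t_0\in[-1,0]$, $x_0=\xi(t_0)$ and $\lambda_0=\lambda(t_0)\ge0$. We consider only those $n$ with $\rho_n\ge K\lambda_0$. Here $K$ is a large constant, and $\varepsilon$ is small in terms of $K$. Put
$$\mu_n=\lambda_0/\rho_n+\varepsilon\rho_n^\theta,\qquad L_n=\log(1/\mu_n).$$
By (3.19), $|\xi-x_0|+\lambda\lesssim\mu_n\rho_n$ on $I^n$. Together with (3.17), this gives $\omega_n\lesssim L_n^{-1/2}$, which is small.

Let $\mathcal H(s,y)=(4\pi\sigma s)^{-1}e^{-|y|^2/(4\sigma s)}$. We define the Gaussian averages of $\Psi$ and their envelope by
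$$a_n=\int\mathcal H(\rho_n^2,y)\,\chi(y)\,\Psi(t_0-\rho_n^2,x_0+y)\,dy,$$
$$b_0=\max\{\varepsilon,|a_0|\},\qquad b_{n+1}=\max\{|a_{n+1}|,\ 2^{-(1-3\delta)}b_n\}.$$
Since $\mathcal H$ has integral one and Gaussian decay, summation over dyadic shells gives $\rho_n^{-1}[\Psi-a_n]_n\lesssim Z_n$. Hence $A_n\lesssim|a_n|+Z_n$ and $b_n\lesssim\varepsilon\rho_n^{-\delta}$.

Insert this bound for $A_j$ into (3.14) and absorb the terms $\omega_jZ_j$. Using (3.16) and $|L_n-L_j|\le|n-j|$, we obtain
$$Z_n\lesssim\varepsilon\rho_n^\gamma+b_nL_n^{-1/2}.\tag{3.20}$$
Let $E_n$ be a fixed multiple of the right side, so large that (3.9) and (3.13) give $\int_{I^n}|\dot\lambda|\le\frac12\rho_n^2E_n$. Set
$$r_n=\lambda_0+\rho_n^2E_n,\qquad\ell_n=\log(\rho_n/r_n).$$
Then $\lambda\le r_n$ on $I^n$. Moreover $\mu_n^2\lesssim r_n/\rho_n\lesssim\mu_n$, so $\ell_n$ is comparable to $L_n$.

We encode the size and the orientation of the bubble in the vector
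$$\mathbf p=\lambda R\,\mathbf e\in\mathbb C^3,\qquad\mathbf e=e_1-ie_2.$$

**Proposition 3.6.** *For all $n$ with $\rho_n\ge K\lambda_0$ and all $t_1,t_2\in I^n$,*
$$a_{n+1}=\Big(1-\frac{\log2}{\ell_n}\Big)a_n+O\big(b_nL_n^{-3/2}+\varepsilon\rho_n^\gamma\big),\tag{3.21}$$
$$\mathbf p(t_2)-\mathbf p(t_1)=\frac{\sigma}{2\ell_n}\Big((t_2-t_1)\,a_n+O(\rho_n^2E_n)\Big)+O(\rho_n\mu_n^{2\theta}).\tag{3.22}$$

*Proof.* We drop the index $n$ on $\rho,\mu,r,\ell,E$. Let $\Psi_s(t)$ be the mean of $\Psi(t)$ over $B_s(\xi(t))$. Put
$$\mathcal R(t)=\|N\|_{L^2(B^n)}+\varepsilon\rho^\theta\|v\|_{L^\infty(B^n)}+\varepsilon\rho^\gamma.$$
By (3.13), (3.19) and (3.20), $\int_{I^n}\mathcal R\lesssim\rho^2E$.

*Step 1: The mean of $\Psi$ at radius $r$ is small on average in time.* We claim that
$$\Big|\int_{t_1}^{t_2}\Psi_r\,dt\Big|\lesssim\rho^2E.\tag{3.23}$$
If $\lambda_0\ge\rho^2E$, then $\lambda\ge r/4$ on $I^n$, and the claim follows from (3.10).

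Otherwise $r\le2\rho^2E$. With $y=x-\xi(t)\in\mathbb C$, we test (3.7) with
$$k=\frac y{\bar y}\big(\chi_r(y)-\chi_{\lambda(t)}(y)\big).$$
In distributions $D^2(y/\bar y)=4\pi\delta_0$. Hence, away from the origin, $D^2(\chi\,y/\bar y)$ is a smooth function supported in an annulus, with integral $-4\pi$. By Poincaré's inequality and (3.10),
$$\int D^2k\ \Psi=-4\pi\Psi_r+O(\mathcal R).$$

By (3.9), $|\partial_tk+v\cdot\nabla k|\lesssim(|v-\bar v|+\mathcal R)/(|y|+\lambda)$. The quadratic mean of $v-\bar v$ over $B_{2^j\lambda}(\xi)\subset B^n$ is bounded both by $C(1+j)\|\nabla v\|_{L^2(B^n)}$ and by $2\|v\|_{L^\infty(B^n)}$. We pair the first bound with the term $(\lambda/r)^\theta$ of (3.17) and the second with the other term. Summation over dyadic annuli gives
$$\int|\partial_tk+v\cdot\nabla k|\,|\Gamma|\lesssim\mathcal R.$$
Moreover $\int|kJ'|\lesssim\mathcal R$ by (3.8), and (3.16) gives $\int_{B^n}|G|/|y|\lesssim\varepsilon\rho^\gamma$. Thus
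$$\frac d{dt}\int k\,\Gamma=-4\pi\sigma\Psi_r+O(\mathcal R).$$
Since $|\int k\,\Gamma|\lesssim r\lesssim\rho^2E$, this proves (3.23).

*Step 2: The flux.* Let $j(t)=\int_{B^n}J$. We test (3.6) with $\Lambda(x-\xi(t))$, where
$$\Lambda=\int_r^\rho\chi_s\,\frac{ds}s.$$
We have $|\nabla\Lambda|\lesssim1/|y|$, $\|\Lambda\|_2\lesssim\rho$ and $\Delta\Lambda=|y|^{-1}\partial_{|y|}(\chi_r-\chi_\rho)$. Therefore
$$\int\Delta\Lambda\ \Psi=2\pi(\Psi_{\rho/2}-\Psi_r)+O(\mathcal R).$$
The terms with $G$ and with $(v-\dot\xi)\cdot\nabla\Lambda$ are $O(\mathcal R)$, because $\int_{B^n}|\Psi|/|y|\lesssim\varepsilon\rho^\theta$.

Next, $|\Lambda-\ell|\le\min\{\ell,\log^+(4|y|/r)\}$. So (3.17) gives
$$\|(\Lambda-\ell)\nabla u\|_{L^2(B^n)}\lesssim1+\ell\varepsilon\rho^\theta\lesssim1.$$
By (3.8), $\int\Lambda J=\ell j+O(\mathcal R)$. We have shown that
$$\frac d{dt}\int\Lambda\,(\Psi-a_n)=2\pi\sigma(\Psi_{\rho/2}-\Psi_r)+\ell j+O(\mathcal R).$$
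The integral on the left is $O(\rho^2E)$, and $\Psi_{\rho/2}=a_n+O(E)$. With (3.23) we obtain
$$\int_{t_1}^{t_2}j\,dt=-\frac{2\pi\sigma}\ell\Big((t_2-t_1)\,a_n+O(\rho^2E)\Big).\tag{3.24}$$

*Step 3: Proof of (3.21).* Test (3.6) with $\mathcal H(t_0-t,x-x_0)\chi(x-x_0)$ between the times $t_0-\rho^2$ and $t_0-\rho^2/4$. By (3.16), the terms containing $G$, $\Psi\otimes v$ or derivatives of $\chi$ contribute $O(\varepsilon\rho^\gamma)$.

By (3.17), $\||x-x_0|\nabla u\|_{L^2(B^n)}\lesssim\rho\mu^\theta$. On the shell at distance $2^k\rho$ from $x_0$, the $L^2$-norm of $\nabla u$ is $O(2^k\mu^\theta)$, and $Z_{n-k}\le2^kZ_n$. In the term with $J$ we may therefore replace the test function by $\mathcal H(t_0-t,0)1_{B^n}$, at a cost $O(\mu^\theta Z_n)=O(E/\ell)$. Hence
$$a_{n+1}-a_n=\int_{t_0-\rho^2}^{t_0-\rho^2/4}\frac{j(t)\,dt}{4\pi\sigma(t_0-t)}+O\Big(\frac E\ell+\varepsilon\rho^\gamma\Big).$$
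By (3.24) and an integration by parts, the integral equals $-(\log2)a_n/\ell+O(E/\ell)$. This gives (3.21).

*Step 4: Proof of (3.22).* We use the identities
$$J=\operatorname{div}(\Psi\otimes v)-\bar D\big((v\cdot\nabla u)^\sharp\big)-2i\,\partial_tu\times\bar Du,$$
$$\partial_t\mathbf q=\partial_1(\partial_tu\times\partial_2u)-\partial_2(\partial_tu\times\partial_1u).$$
Put $z=x-x_0$. Test the first identity with $\chi_\rho(z)$, test the second with $2z\chi_\rho(z)$, and add. The terms without a derivative on $\chi_\rho$ cancel. What remains is supported in $\rho/4\le|z|\le\rho$, where the $L^2$-norm of $\nabla u$ is $O(\mu^\theta)$. Thus
$$\Big|\frac d{dt}\int2z\chi_\rho\,\mathbf q+j\Big|\lesssim\mu^\theta\big(\|N\|_{L^2(B^n)}+\|v\|_{L^\infty(B^n)}\big).$$
The time integral of the right side is $O(\rho\mu^{2\theta})$.

For the bubble itself, explicit integration over $\mathbb R^2$ gives $\int\mathbf q=0$ and $\int z\,\mathbf q=2\pi\mathbf p$. The density $\mathbf q$ is quadratic in $\nabla u$. We have $\|\nabla(u-U_g)\|_{L^2(B^n)}\lesssim\mu^\theta$ by (3.17), and $\||z|\nabla U_g\|_{L^2(B^n)}\lesssim\rho\mu^\theta$. It follows that
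$$\int2z\chi_\rho\,\mathbf q=4\pi\mathbf p+O(\rho\mu^{2\theta}).$$
Now (3.24) gives (3.22). $\square$

### 3.4 Conclusion

By Lemma 3.3, we may assume (3.1)–(3.3) with $\xi(0)=0$ and $\lambda(0)=0$.

*Proof of Theorem 2.3.* Take $t_0=0$. Proposition 3.6 then holds for all $n$, and $L_n\gtrsim n$. Since $\varepsilon\rho_n^\gamma\le2^{-\delta n}b_n$, the recursion (3.21) reads
$$a_{n+1}=\Big(1-\frac{\log2}{\ell_n}\Big)a_n+O(b_nn^{-3/2}).\tag{3.25}$$
Let $n_1$ be a large integer, depending only on $\nu,\alpha,\beta,\delta$.

Suppose first that $b_n=|a_n|$ for some $n\ge n_1$. Then
$$|a_{n+1}|\ge(1-C/n)\,b_n\ge2^{-(1-3\delta)}b_n,$$
so $b_{n+1}=|a_{n+1}|$. By induction this holds for all later indices. By (3.25), $|a_n|$ then lies between two powers of $n$, and therefore $\ell_n=n\log2+O(\log n)$ as $n\to\infty$. Thus (3.25) becomes
$$n\,a_{n+1}=(n-1)\,a_n+O\big(n^{-3/2}(n-1)|a_n|\big).$$
The relative errors are summable, so $na_n$ converges to some $a_*\ne0$.

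For $t<0$ choose $n$ with $\rho_{n+1}^2\le|t|<\rho_n^2$. In (3.22) take $t_1=t$ and let $t_2\uparrow0$. We have $E_n=o(|a_n|)$ and $\rho_n\mu_n^{2\theta}\lesssim\rho_n^{1+2\theta^2}$, where $1+2\theta^2>2$. Hence
$$\frac{\big|\log|t|\big|^2}{|t|}\,\mathbf p(t)\to-2\sigma(\log2)\,a_*\ne0.$$
The real and imaginary parts of $\mathbf p$ determine $\lambda$ and $R\in SO(3)$ continuously. This proves (i).

In the remaining case, $b_n=2^{-(1-3\delta)}b_{n-1}$ for all $n\ge n_1$, and so
$$|a_n|+E_n\lesssim\varepsilon\rho_n^{1-3\delta}\qquad\text{for all }n.\tag{3.26}$$
Then $\lambda(t)\le r_n\lesssim|t|^{3(1-\delta)/2}$. If (i) fails, this case occurs for every $\delta$, which gives (ii). $\square$

*Proof of Theorem 2.4.* Let $t_0\in[-1,0)$ and write $\lambda_0=\lambda(t_0)=2^{-n_0}$. Then $\ell_n\le(n_0-n)\log2$. Since $L_n$ is large and comparable to $\ell_n$, (3.21) implies
$$b_{n+1}\le\Big(1-\frac1{2(n_0-n)}\Big)b_n+C\varepsilon\rho_n^\gamma.$$
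Iteration gives $b_n\lesssim\varepsilon\,((n_0-n)/n_0)^{1/2}$. By (3.20), for the centre $(t_0,\xi(t_0))$ and $\rho_n\ge\lambda_0$,
$$A_n\lesssim\Theta(\rho_n),\qquad\Theta(\rho):=\Big(\frac{\log(2+\rho/\lambda_0)}{|\log\lambda_0|}\Big)^{1/2}.\tag{3.27}$$
The finitely many scales between $\lambda_0$ and $K\lambda_0$ are covered by $A_{n+1}\le2A_n$.

Now take any centre $(t_0,x)$ with $x\in B_1$, and put $d=|x-\xi(t_0)|+\lambda_0$. By (3.12) and (3.19), $\lambda\lesssim\lambda_0+\rho_n^{1+\theta}$ on $I^n$.

If $\rho_n\ge d/4$, then (3.27) holds for this centre too, by inclusion of cylinders. By (3.17), $\|\nabla u\|_{L^{4/3}(B^n)}\lesssim\lambda^{1/2}+\rho_n^{1/2+\theta}$. Since $\|\Psi\|_{L^4(Q^n)}\lesssim\rho_nA_n$, we get
$$\rho_n^{-3}\int_{Q^n}|S|\lesssim\Theta(\rho_n)\big((\lambda_0/\rho_n)^{1/2}+\rho_n^{\theta/2}\big).$$

If $\rho_n<d/4$, then (3.12) and (3.18) give $\omega_n\lesssim(\rho_n/d)^\theta$. Let $k$ be the last index with $\rho_k\ge d/4$. From (3.14), (3.16) and $d^\gamma\lesssim\Theta(d)$ we obtain
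$$A_n\lesssim A_k+\sum_{k\le j<n}X_j\lesssim\Theta(d)+\sum_{k<j<n}\omega_jA_j.$$
The $\omega_j$ in this sum are summable, so $A_n\lesssim\Theta(d)$. Using (3.18) again,
$$\rho_n^{-3}\int_{Q^n}|S|\lesssim\Theta(d)\big((\rho_n\lambda_0/d^2)^\theta+\rho_n^{\theta^2}\big).$$

The other parts of $\Sigma$ contribute $O(Y_n)$. In both cases, therefore,
$$\rho_n^{-3}\int_{Q^n}|\Sigma|\lesssim\rho_n^{1/4}+|\log\lambda_0|^{-1/2}\min\Big\{\frac{\rho_n}{\lambda_0},\frac{\lambda_0}{\rho_n}\Big\}^{1/4}.$$
The right side is summable over $n$, uniformly in $\lambda_0$. By (3.11) and the kernel bounds of Lemma A.2, $v$ is bounded in $Q_1$.

For two points at a small distance $h$, the same argument applies with the additional factor $\min\{1,h/\rho_n\}$. It gives
$$|v(t_0,x)-v(t_0,x')|\lesssim h^{1/4}+|\log\lambda_0|^{-1/2}\min\{1,h/\lambda_0\}^{1/4}\lesssim|\log h|^{-1/2}.$$
By (1.1) and (2.2), $v$ is weakly continuous in $L^2(\Omega)$ up to time $T$. Together with equicontinuity in $x$, this gives joint continuity.

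Finally, for $t_0=0$ we have $E_n\to0$ in both cases of the preceding proof. Hence $\int_t^0|\dot\xi-\bar v|=o(|t|)$ by (3.9), which gives the formula for $\xi$. $\square$

## 4 Proof of Theorem 2.5

We combine (3.22) with a topological argument. That collapse should be found along one-parameter families was predicted in the equivariant setting by van den Berg and Williams [4]. We need two standard facts, in which the constants may depend on all data.

**Lemma 4.1.** *(a) There is $\eta_\Omega>0$ such that a strong solution on $[0,T)$ extends beyond $T$ if $\sup_{t,x}\|\nabla M(t)\|_{L^2(\Omega\cap B_r(x))}\le\eta_\Omega$ for some $r>0$.*

*(b) Strong solutions on a common compact interval depend continuously on their data, uniformly in time with values in $L^2\times L^2\times H^1$.*

*Proof.* (a) The localized Ladyzhenskaya inequality [15] and (2.3) give $M\in L^2H^2$. Let $\mathsf Z=(v,F,\nabla M)$. Test (1.1) with the Stokes operator applied to $v$, test (1.2) with $-\Delta F$, and test the gradient of (1.3) with $-\nabla\Delta M$. The leading precession term cancels. Up to lower-order terms, the nonlinear terms are bounded by $C(\|\mathsf Z\|_4\|\nabla\mathsf Z\|_4+\|\mathsf Z\|_6^3)\|\mathsf Z\|_{H^2}$. By interpolation, $y=1+\|\nabla v\|_2^2+\|\nabla F\|_2^2+\|\Delta M\|_2^2$ satisfies $y'\le Cy^2$; compare [8]. Since $y$ is integrable, it is bounded, and local existence can be applied at time $T$.

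(b) Fix one solution, and let $(\hat v,\hat F,\hat M)$ be its difference from another. Test the equations for the difference with $\hat v$, $\hat F$ and $\hat M-\Delta\hat M$. Let $y$ and $\mathcal D$ be the squared norms of the difference in $L^2\times L^2\times H^1$ and in $H^1\times H^1\times H^2$. The leading precession term cancels again, and Ladyzhenskaya's inequality gives
$$y'+c\mathcal D\le C(1+\|\mathsf Z\|_{H^2}^2)\,y+Cy^{1/2}\mathcal D,$$
where $\mathsf Z$ belongs to the fixed solution. For small $y(0)$ the last term can be absorbed, and Gronwall's lemma applies. $\square$

*Step 1: The data.* Take a nonzero $\zeta\in C_c^\infty((1,2))$ and put
$$h_0(z)=\zeta(|z|)/z,\qquad\psi_0=2\bar Dh_0=2\zeta'(|z|)/|z|,\qquad\psi(t)=e^{\sigma t\Delta}\psi_0.$$
The function $B(t)=\frac\sigma2\int_0^t\psi(s,0)\,ds$ is analytic for $t>0$. It is not identically zero, by uniqueness for the Laplace transform in the variable $|z|^2$.

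Let $t_*\in(0,1)$ be the first time at which $|B|$ reaches some small positive regular value. Then $B'(t_*)\ne0$, and $B(t)\ne B(t_*)$ for $t<t_*$. For small $\iota>0$, the map
$$\Phi(s,t)=B(t)-B(t_*)+i\iota sB'(t_*),\qquad(s,t)\in\mathcal Q:=[-1,1]\times[0,t_*+\iota],$$
vanishes only at $(0,t_*)$. Its winding number on $\partial\mathcal Q$ is $\pm1$.

For small $\varepsilon$ and $s\in[-1,1]$, define the smooth map
$$u_0(z)=\mathcal P\Big(\frac{\varepsilon\,\Phi(s,0)}{|\log\varepsilon|}\,\frac{\chi_4(z)}z+\varepsilon h_0(z)\Big).$$
It has degree one and equals $e_3$ outside $B_2$. On $B_1$ it is a bubble with $\mathbf p=\varepsilon|\log\varepsilon|^{-1}\Phi(s,0)\,\mathbf e$. Moreover, $\Psi(u_0)=\varepsilon\psi_0\mathbf e+o(\varepsilon)$ in $L^2$. By (3.4), its energy is $4\pi+O(\varepsilon^2)$.

Fix $\bar x\in\Omega$ and $R_0\in SO(3)$ with $R_0e_3=e_1$. Put $K_\varepsilon=e^{1/\varepsilon^2}$ and choose $r>0$ with $B_{rK_\varepsilon}(\bar x)\subset\Omega$. The curve of data is
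$$v_0=0,\qquad F_0=0,\qquad M_0(x)=R_0\,u_0((x-\bar x)/r).$$
From now on we allow any continuous perturbation of this curve that is sufficiently small in $C^2$, depending on $\varepsilon$ and $r$. We work with the rescaled pair $(v,u)=(rv,R_0^{-1}M)(r^2t,\bar x+rx)$, whose maximal existence time we denote by $T_s$. All estimates below are uniform in $s$ and in $t<\min\{T_s,1\}$.

*Step 2: Verification of (3.2) and (3.3).* For $t>0$, the terms $f$ and $\Sigma_0$ are $o(\varepsilon)$. Extend $(v,u)$ to negative times by its initial value. Since $u_0$ is a bubble on $B_1$, the extension solves (3.1) with $f$ and $\Sigma_0$ of size $O(\varepsilon)$ in $L^\infty$.

Consider a maximal time interval on which $\|\nabla(u-U_g)\|_2+|\xi|+\lambda\le\varepsilon^{1/2}$, with the norm taken over the whole rescaled domain. At each such time there is a radius $\varrho\in[K_\varepsilon^{1/2},K_\varepsilon]$ with $\varrho\int_{\partial B_\varrho}|\nabla u|^2\lesssim\varepsilon^2$. The extension (A.3) across this circle has degree one, so (3.4) gives
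$$\tfrac12\int_{B_\varrho}|\nabla u|^2\ge4\pi+\tfrac14\int_{B_\varrho}|\Psi|^2-C\varepsilon^2.$$

The initial energy is $4\pi+O(\varepsilon^2)$. Hence (2.2) gives (3.3) with $C\varepsilon$. It also shows that $\Psi$ inside $B_\varrho$ and $\nabla u$ outside $B_\varrho$ are $O(\varepsilon)$ in $L^2$. By (A.4) and the proof of Lemma 3.1, $\|\nabla(u-U_g)\|_2\lesssim\varepsilon$. Then (3.9) gives $\lambda\lesssim\varepsilon$, and (3.12) gives $|\xi|\lesssim\varepsilon$. These bounds improve the assumption, so they hold for all $t<\min\{T_s,1\}$. Section 3 thus applies, with $C\varepsilon$ in place of $\varepsilon$, after a shift in time.

*Step 3: The motion of the bubble.* As in Lemma 3.1, $\Psi$ is $O(\varepsilon)$ in $L^\infty L^2\cap L^2H^1$ on the ball of radius $\frac12K_\varepsilon^{1/2}$. On compact subsets of $\mathbb R^2\setminus\{0\}$, the terms $J$, $G$ and $\Psi\otimes v$ are $o(\varepsilon)$ in $L^1L^1$.

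Let $\phi\in C_c^\infty(\mathbb R^2)$. Test (3.6) on $(0,t)$ with $\eta\,e^{\sigma(t-t')\Delta}\phi$, where $\eta\in C_c^\infty(\mathbb R^2\setminus\{0\};[0,1])$. Let first $\varepsilon\to0$, and then $\eta\to1$ with $\|\nabla\eta\|_2\to0$. This gives
$$\int\phi\,\Psi(t)=\varepsilon\,\mathbf e\int\phi\,\psi(t)+o(\varepsilon).$$
Consequently, for fixed $n$ and any centre $(t_0,\xi(t_0))$, as $\varepsilon\to0$,
$$a_n=\varepsilon\big(\psi(t_0,0)\,\mathbf e+O(\rho_n)+o(1)\big),\qquad E_n\lesssim\varepsilon(\rho_n^\gamma+o(1)),\qquad\frac{\ell_n}{|\log\varepsilon|}\to1.\tag{4.1}$$
Sum (3.22) over consecutive intervals of length at most $\rho_n^2$. Letting first $\varepsilon\to0$ and then $n\to\infty$, we find
$$\frac{|\log\varepsilon|}\varepsilon\,\mathbf p(t)=\Phi(s,t)\,\mathbf e+o(1).\tag{4.2}$$

*Step 4: Collapse.* The vector $\mathbf p$ takes values in the manifold
$$\mathcal M=\{\lambda R\,\mathbf e:\ \lambda>0,\ R\in SO(3)\}\cong(0,\infty)\times SO(3).$$
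The circle $\{e^{i\vartheta}\mathbf e\}$ corresponds to the rotations about $e_3$, so it is not contractible in $\mathcal M$.

Suppose that $T_s>t_*+\iota$ for all $s$. By Lemma 4.1(b), the left side of (4.2) is then a continuous map $\mathcal Q\to\mathcal M$. For small $\varepsilon$, its boundary values are homotopic in $\mathcal M$ to the loop $\Phi\mathbf e|_{\partial\mathcal Q}$, which is not contractible. This is a contradiction.

Hence $T_s\le t_*+\iota$ for some $s$. By Step 2 and Lemma 4.1(a), the limit of $\lambda$ at $T_s$ must be zero. By (3.17), the singularity is simple.

It follows from (4.2) that $T_s\to t_*$ as $\varepsilon\to0$. Since $\psi(t_*,0)\ne0$, (4.1) with $t_0=T_s$ contradicts (3.26) if $n$ is large and $\varepsilon$ is small. The singularity is therefore of type (i). $\square$

## Appendix A: Useful inequalities

We write $\|h\|_{L^{2,1}}=\int_0^\infty|\{|h|>s\}|^{1/2}\,ds$. On a ball or dyadic annulus of radius $r$, the coarea formula and the isoperimetric inequality give
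$$\|h\|_{L^{2,1}}\lesssim\|\nabla h\|_1+r^{-1}\|h\|_1.\tag{A.1}$$

If $u\in H^2(B_{2r};\mathbb S^2)$ and $\|\nabla u\|_{L^2(B_{2r})}$ is below an absolute constant, then (see [15])
$$\|\nabla^2u\|_{L^2(B_r)}\lesssim\|\tau\|_{L^2(B_{2r})}+r^{-1}\|\nabla u\|_{L^2(B_{2r})}.\tag{A.2}$$

Suppose that $r\int_{\partial B_r}|\nabla u|^2$ is small. Interpolating linearly to a constant and projecting onto the sphere extends $u|_{B_r}$ to a map $\tilde u:\mathbb R^2\to\mathbb S^2$, constant outside $B_{2r}$, with
$$\int_{\mathbb R^2\setminus B_r}|\nabla\tilde u|^2\lesssim r\int_{\partial B_r}|\nabla u|^2.\tag{A.3}$$

The rigidity theorem of Bernand-Mantel, Muratov and Simon [5] states that every finite-energy map $\tilde u:\mathbb R^2\to\mathbb S^2$ of degree one satisfies
$$\inf_g\|\nabla(\tilde u-U_g)\|_2^2\le C\Big(\tfrac12\|\nabla\tilde u\|_2^2-4\pi\Big).\tag{A.4}$$

**Lemma A.1.** *Let $\theta_1=1-\delta/2$. There is $\eta_1>0$ with the following property. Let $u\in H^2(B_{r_2};\mathbb S^2)$ and $r_1\ge0$ satisfy $\|\nabla u\|_{L^2(B_{r_2}\setminus B_{r_1})}\le\eta_1$. For $r>0$ with $2r_1\le r\le r_2/4$, put $\varpi=\min\{|x|/r,\ r/|x|\}^{2\theta_1}$. Then*
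$$\int_{B_{2r}\setminus B_r}|\nabla u|^2\lesssim\int_{B_{r_2}\setminus B_{r_1}}\varpi|\Psi|^2+\int_{(B_{2r_1}\setminus B_{r_1})\cup(B_{r_2}\setminus B_{r_2/2})}\varpi|\nabla u|^2.$$

*Proof.* Choose $\iota>0$ with $(1+\iota)\theta_1<1$. Applying (A.3) on one suitable circle, we find an integer $k$ such that $\mathcal A(s)=\int_{B_s}q-4\pi k$ is $O(\eta_1^2)$ for all $s\in(r_1,r_2)$. We claim that
$$|\mathcal A(s)|\le s\int_{\partial B_s}\Big(\frac{1+\iota}4|\nabla u|^2+C_\iota|\Psi|^2\Big).$$

If $s\int_{\partial B_s}|\nabla u|^2$ is below a threshold depending on $\iota$, the image of the circle lies in a small cap. The isoperimetric inequality then gives $|\mathcal A(s)|\le(1+\frac\iota3)\frac s2\int_{\partial B_s}|\partial_{\rm tan}u|^2$. The claim follows because $\big||\partial_{\rm tan}u|-|\partial_{\rm rad}u|\big|\le|\Psi|$. Above the threshold the claim is trivial, provided $\eta_1$ is small.

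Let $\zeta$ be a radial cutoff that equals $1$ on $[2r_1,r_2/2]$, is supported in $[r_1,r_2]$ and satisfies $s|\zeta'(s)|\lesssim1$. By (3.4),
$$\tfrac12\int\zeta\varpi|\nabla u|^2=\tfrac14\int\zeta\varpi|\Psi|^2-\int_{r_1}^{r_2}(\zeta\varpi)'\mathcal A\,ds.$$
Since $s|\varpi'|=2\theta_1\varpi$, the gradient term produced by $\zeta\varpi'$ has the factor $\frac12(1+\iota)\theta_1<\frac12$ and can be absorbed. $\square$

For a tensor field $\Sigma$ that vanishes at large negative times, let $w=\mathcal O*\Sigma$ be the solution, starting from zero, of
$$\partial_tw-\nu\Delta w+\nabla p=\operatorname{div}\Sigma,\qquad\operatorname{div}w=0\quad\text{in }\mathbb R^2.$$
The last estimate below is a variant of an inequality of Yamazaki [18].

**Lemma A.2.** *We have $|\mathcal O|\lesssim(\sqrt t+|x|)^{-3}$ and $|\nabla\mathcal O|\lesssim(\sqrt t+|x|)^{-4}$. For $\Sigma\in L^2L^2$, the field $w$ is continuous in time with values in $L^2$, and*
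$$\int_{-\infty}^t\int\Sigma:\nabla w\le0,\qquad\|w\|_{L^\infty L^2}+\|w\|_{L^4L^4}+\|\nabla w\|_{L^2L^2}\lesssim\|\Sigma\|_{L^2L^2}.$$
*Moreover, $\|w\|_{L^2L^\infty}\lesssim\|\Sigma\|_{L^2L^{2,1}}$.*

*Proof.* The kernel bounds are the classical bounds for derivatives of the Oseen tensor. The displayed statements follow from the energy identity and Ladyzhenskaya's inequality.

For a measurable set $E\subset\mathbb R^2$, the kernel bound gives
$$\big\||\mathcal O(t)|*1_E\big\|_\infty\lesssim\min\{t^{-1/2},\ |E|\,t^{-3/2}\}.$$
The right side decreases in $t$ and has integral $4|E|^{1/2}$. Integrating over the level sets of $|\Sigma(s)|$, we find that $\|\mathcal O(t)*\Sigma(s)\|_\infty$ is bounded by a decreasing function of $t$ whose integral is $O(\|\Sigma(s)\|_{L^{2,1}})$.

Let $\phi\in L^2(\mathbb R)$ be nonnegative, and let $\phi^*$ be its Hardy–Littlewood maximal function. Then
$$\int\phi(t)\|w(t)\|_\infty\,dt\lesssim\int\phi^*(s)\|\Sigma(s)\|_{L^{2,1}}\,ds\lesssim\|\phi\|_2\|\Sigma\|_{L^2L^{2,1}}.\qquad\square$$

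## References

[1] S. B. Angenent, J. Hulshof, H. Matano, The radius of vanishing bubbles in equivariant harmonic map flow from $D^2$ to $S^2$, *SIAM J. Math. Anal.* 41 (2009).

[2] B. Benešová, J. Forster, C. Liu, A. Schlömerkemper, Existence of weak solutions to an evolutionary model for magnetoelasticity, *SIAM J. Math. Anal.* 50 (2018).

[3] J. B. van den Berg, J. Hulshof, J. R. King, Formal asymptotics of bubbling in the harmonic map heat flow, *SIAM J. Appl. Math.* 63 (2003).

[4] J. B. van den Berg, J. F. Williams, (In-)stability of singular equivariant solutions to the Landau–Lifshitz–Gilbert equation, *European J. Appl. Math.* 24 (2013).

[5] A. Bernand-Mantel, C. B. Muratov, T. M. Simon, A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\mathbb R^2$ to $\mathbb S^2$, *Arch. Ration. Mech. Anal.* 239 (2021).

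[6] K.-C. Chang, W.-Y. Ding, R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, *J. Differential Geom.* 36 (1992).

[7] J. Dávila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, *Invent. Math.* 219 (2020).

[8] F. De Anna, J. Kortum, A. Schlömerkemper, Struwe-like solutions for an evolutionary model of magnetoviscoelastic fluids, arXiv:2103.01647.

[9] Y. He, Z. Li, C. Song, Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow, arXiv:2610.34132.

[10] M. Kalousek, J. Kortum, A. Schlömerkemper, Mathematical analysis of weak and strong solutions to an evolutionary model for magnetoviscoelasticity, arXiv:1904.07179.

[11] C.-C. Lai, F. Lin, C. Wang, J. Wei, Y. Zhou, Finite time blow-up for the nematic liquid crystal flow in dimension two, arXiv:1908.10955.

[12] P. Raphaël, R. Schweyer, Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow, *Anal. PDE* 7 (2014).

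[13] M. Rupflin, A. Waldron, S. Woodward, Topping's conjecture for solutions of harmonic map flow with isolated bubbles, arXiv:2610.13746.

[14] C. Song, A. Waldron, Harmonic map flow for almost-holomorphic maps, arXiv:2009.07242.

[15] M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, *Comment. Math. Helv.* 60 (1985).

[16] P. Topping, Rigidity in the harmonic map heat flow, *J. Differential Geom.* 45 (1997).

[17] J. Wei, Q. Zhang, Y. Zhou, Finite-time singularity formations for the Landau–Lifshitz–Gilbert equation in dimension two, arXiv:2210.05800.

[18] M. Yamazaki, The Navier–Stokes equations in the weak-$L^n$ space with time-dependent external force, *Math. Ann.* 317 (2000).
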